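\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\Hm}{\mathbb H^m}
\newcommand{\CG}{\mathcal G}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\me}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\KL}[2]{\mathrm D\!\left(#1\,\middle\|\,#2\right)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]

\title{Crystallisation of hard spheres in hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that hard spheres crystallise in the $m$-dimensional hyperbolic space for every $m\ge2$: for all large radii and all activities $\lambda\ge1$, there is a Gibbs measure whose symmetry group is a cocompact lattice and whose intensity is a non-constant periodic function. We obtain it by running the heat-bath dynamics on compact quotients of large girth, where an entropy inequality prevents a dense periodic packing from melting.
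\end{abstract}

\section{Introduction}

Consider the Euclidean space $\mathbb R^m$ or the hyperbolic space $\Hm$, with its distance $d$ and volume $\mu$. Given $R>0$, call a set $X$ of points an \emph{$R$-packing} if $d(x,y)\ge 2R$ for all distinct $x,y\in X$. Informally, the \emph{hard-sphere model} with radius $R$ and \emph{activity} $\lambda>0$ is the Poisson process of intensity $\lambda\mu$ conditioned on being an $R$-packing. This event has probability zero, so one works with \emph{Gibbs measures}: laws of random $R$-packings that have the prescribed conditional distribution in every bounded region (see Section~\ref{se:Gibbs}). The \emph{intensity} of a Gibbs measure is the function $u$ that gives the expected number of points per unit volume at each location.

The rules of the model are invariant under all isometries, but an individual Gibbs measure need not be. By a \emph{lattice} we mean a discrete cocompact group of orientation-preserving isometries. We call a Gibbs measure \emph{crystalline} if its orientation-preserving symmetries form a lattice and its intensity is not constant. The \emph{crystallisation problem} asks whether such a measure exists, that is, whether identical particles with an isotropic interaction can form a periodic pattern in thermal equilibrium. See Radin~\cite{Radin} and Blanc and Lewin~\cite{BL} for its history.

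In $\mathbb R^3$, crystallisation of hard spheres has been expected since the simulations of Alder and Wainwright~\cite{AW}. In $\mathbb R^2$ it is impossible, since Richthammer~\cite{Richthammer} proved that every Gibbs measure is translation-invariant. For $m\ge3$ the problem is open, and even the existence of two distinct Gibbs measures is not known in any Euclidean space (see~\cite{BMP}). There has been recent progress on the range of activities with a unique Gibbs measure~\cite{GJMPPS} and on phase transitions for other continuum interactions~\cite{DR,OpenAI}.

The purpose of this paper is to solve the crystallisation problem in hyperbolic space, in every dimension, for spheres of large radius.

Let us recall what is known in $\Hm$. Hard discs in $\mathbb H^2$ were studied numerically by Modes and Kamien~\cite{MK}. A general theorem of Michelen and Perkins~\cite{MP} shows that the Gibbs measure is unique, and hence not crystalline, if $\lambda<\me/V(2R)$, where $V(r)$ is the volume of an $r$-ball. The closest result to ours is that of Bowen, Michelen and Perkins~\cite{BMP}, who proved that the model in $\mathbb H^2$ has a phase transition: for suitable radii, the Gibbs measure fails to be unique at high activity. Non-uniqueness alone does not produce a periodic state, and we know of no construction of a crystalline Gibbs measure for hard spheres in any $\Hm$. Our main result is the following.

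\begin{theorem}\label{th:main}
For every $m\ge2$ there is $R_0$ such that, for every $R\ge R_0$ and every $\lambda\ge1$, the hard-sphere model in $\Hm$ has a crystalline Gibbs measure. Moreover, it can be chosen so that its intensity $u$ satisfies
\begin{equation}\label{eq:peak}
 \max u\ \ge\ \me^{(m-1)R/4}\,\bar u,
\end{equation}
where $\bar u>0$ is the mean of $u$ over a fundamental domain of the symmetry group.
\end{theorem}

In particular, Richthammer's theorem has no analogue in $\mathbb H^2$. In fact, many unrelated crystals exist at the same parameters. Call two lattices \emph{commensurable} if, after one of them is conjugated by an isometry, they have a common subgroup of finite index.

\begin{theorem}\label{th:many}
For every $m\ge2$ and $J\ge1$ there is $R_0$ such that, for every $R\ge R_0$ and every $\lambda\ge1$, the hard-sphere model in $\Hm$ has $J$ crystalline Gibbs measures whose symmetry groups are pairwise incommensurable.
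\end{theorem}

Both results come from a criterion which says that every sufficiently dense periodic packing gives rise to a crystal. The \emph{point density} of a periodic packing is its number of points per unit volume of a fundamental domain. Define the constants $w=w(m)$ and $\beta=\beta(m)$ by
\[
 V(w)=\me^2,\qquad \beta:=\begin{cases}1,&\text{if }m=2,\\ 2,&\text{if }m\ge3.\end{cases}
\]

\begin{theorem}\label{th:criterion}
For every $m\ge2$ there is $R_0$ such that the following holds for all $R\ge R_0$ and $\lambda\ge1$. Suppose that a lattice $\Gamma$ preserves an $(R+w)$-packing in $\Hm$ of point density at least $\me^{-(m-1+3\beta/5)R}$. Then the hard-sphere model with radius $R$ and activity $\lambda$ has a crystalline Gibbs measure which satisfies~\eqref{eq:peak} and is invariant under a finite-index subgroup of~$\Gamma$.
\end{theorem}

Our method needs the radius to be large, and it says nothing about $\mathbb R^m$. Also, we do not claim that the measures that we construct are extremal among all Gibbs measures.

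The proof follows the scheme by which Gil Fern\'andez, Kim, Liu and Pikhurko~\cite{GKLP} carried the packing bound of Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} over to the Bowen--Radin density~\cite{BR} of $\Hm$. One replaces $\Hm$ by a compact quotient of large girth, discretises the problem there, and lifts the outcome to an invariant random packing. (They discretise by a Poisson sample; for us a fixed net suffices.) On the quotient we run the heat-bath dynamics, starting near the given periodic packing. As the volume is finite, the free energy is monotone, so the packing stays dense and approaches local equilibrium. As the girth is large, the isoperimetry of $\Hm$ applies to the random choices made by the dynamics. This yields an entropy inequality which a dense packing with nearly constant intensity would violate.

Several ingredients have predecessors. The free energy argument goes back to Holley~\cite{Holley}, and was adapted to finite models of non-amenable groups by Shriver~\cite{Shriver}. Deriving entropy inequalities from expansion, by splitting the entropy among independent seeds, is an idea of Cs\'oka, Harangi and Vir\'ag~\cite{CHV}; on trees, such inequalities were applied to balls in~\cite{BGH}. A comparison of dense packings with those generated from independent noise also underlies~\cite{BMP}. Finally, our dense packings for $m\ge3$ come from a congruence calculation of the kind used for systoles by Buser and Sarnak~\cite{BS} and Murillo~\cite{Murillo}.

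\medskip\noindent\textbf{Organisation of the paper.} Sections~\ref{se:Hm} and~\ref{se:Gibbs} contain the background on $\Hm$ and on Gibbs measures. In Section~\ref{se:M} we construct periodic Gibbs measures from the dynamics on finite-volume spaces. The volume and entropy estimates are in Section~\ref{se:Estimates}, and the dense periodic packings are in Section~\ref{se:Dense}. The three theorems are proved in Section~\ref{se:Proof}. Throughout, $m\ge2$ is fixed, and implicit constants may depend on it.

\section{Hyperbolic space}\label{se:Hm}

We refer to Ratcliffe~\cite{Ratcliffe} for the standard facts in this section. Let $B_r(x)$ be the closed ball of radius $r$ around $x$. Let $\CG$ be the group of orientation-preserving isometries of $\Hm$. It is a connected Lie group whose Lie algebra $\mathfrak{so}(m,1)$ is simple.

In the upper half-space model, $\Hm$ consists of the pairs $(\mathbf a,y)\in\mathbb R^{m-1}\times(0,\infty)$, and its volume element is $y^{-m}\dd\mathbf a\dd y$. For $s\ge0$, the bijection $\phi_s(\mathbf a,y):=(\mathbf a,\me^{-s}y)$ satisfies
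\begin{equation}\label{eq:flow}
 d(x,\phi_s(x))=s\quad\text{and}\quad \mu(\phi_s(A))=\me^{(m-1)s}\mu(A)
\end{equation}
for every point $x$ and every Borel set $A$.

The \emph{girth} of a lattice $\Gamma\subseteq\CG$ is the infimum of $d(x,\gamma x)$ over $x\in\Hm$ and $\gamma\in\Gamma\setminus\{1\}$. If the girth $g$ is positive, then $M:=\Gamma\backslash\Hm$ is a closed hyperbolic manifold, whose distance and volume we again denote by $d$ and $\mu$. The projection $\Hm\to M$ is $1$-Lipschitz, and it maps every ball of radius less than $g/2$ bijectively onto the corresponding ball of $M$, preserving volume.

\begin{lemma}\label{lm:girth}
For every $g>0$, every lattice $\Gamma$ has a normal subgroup of finite index and girth at least $g$.
\end{lemma}

\begin{proof}
Take a compact set $K$ with $\Gamma K=\Hm$. The set $S$ of those $\gamma\in\Gamma\setminus\{1\}$ that move some point of $K$ by less than $g$ is finite. Every non-identity element that moves some point of $\Hm$ by less than $g$ is conjugate in $\Gamma$ to an element of $S$. Being a finitely generated linear group, $\Gamma$ is residually finite by Malcev's theorem. So it has a normal subgroup of finite index disjoint from $S$, as required.
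\end{proof}

\section{Definition of the Gibbs measures}\label{se:Gibbs}

Let $\Omega$ be the set of all $R$-packings in $\Hm$, including the empty one. Give it the weakest topology in which $X\mapsto\sum_{x\in X}g(x)$ is continuous for every compactly supported continuous function~$g$. Then $\Omega$ is compact and metrisable, and $\CG$ acts on it continuously. Convergence $X_i\to X$ means that, in every ball whose boundary misses $X$, the points of $X_i$ can eventually be matched with those of $X$ so that the matched distances tend to $0$.

The law $\nu$ of a random element $X$ of $\Omega$ is a \emph{Gibbs measure} if, for every bounded Borel set $W$, the conditional law of $X\cap W$ given $X\setminus W$ is that of a Poisson process of intensity $\lambda\mu$ on $W$, conditioned on forming an $R$-packing together with $X\setminus W$. By the theorem of Georgii, Nguyen and Zessin (see~\cite{NZ,Dereudre}), this holds if and only if
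\begin{equation}\label{eq:GNZ}
 \E\sum_{x\in X}f(x,X\setminus\{x\})=\lambda\int_{\Hm}\E\big[f(x,X)\,\one_{d(x,X)\ge2R}\big]\dd\mu(x)
\end{equation}
for every Borel function $f:\Hm\times\Omega\to[0,\infty)$. In particular, the intensity of a Gibbs measure is
\[
 u(x)=\lambda\,\Prob[\,d(x,X)\ge2R\,]>0.
\]
(It is positive since the ball $B_{2R}(x)$ is empty with positive conditional probability.) Any given sphere has zero volume, so it almost surely misses $X$. Hence $u$ is continuous.

Call a continuous function $f:\Hm\times\Omega\to\mathbb R$ a \emph{test function} if there is a compact set $K$ such that $f(x,X)$ vanishes for $x\notin K$ and depends only on $x$ and $X\cap K$. For a Borel set $A\subseteq\Hm$, let
\[
 \Phi_{f,A}(X):=\sum_{x\in X\cap A}f(x,X\setminus\{x\})-\lambda\int_A f(x,X)\,\one_{d(x,X)\ge2R}\dd\mu(x),
\]
and write $\Phi_f:=\Phi_{f,\Hm}$.

\begin{lemma}\label{lm:test}
For every test function $f$, the function $\Phi_f$ is continuous on $\Omega$. If a probability measure $\nu$ on $\Omega$ satisfies $\int\Phi_f\dd\nu=0$ for all test functions $f$, then $\nu$ is a Gibbs measure.
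\end{lemma}

\begin{proof}
Let $X_i\to X$. The sums converge by the above description of convergence. The integrands converge at every $x$ with $d(x,X)\ne2R$, and thus almost everywhere, so the integrals converge as well.

Each side of~\eqref{eq:GNZ} is the integral of $f$ against a locally finite measure on $\Hm\times\Omega$. The test functions include all products $g(x)h(X)$, where $g$ is continuous with compact support and $h$ is a polynomial in the functions that define the topology of $\Omega$. By the Stone--Weierstrass theorem, such $h$ are dense in $C(\Omega)$. So the two measures coincide.
\end{proof}

\begin{lemma}\label{lm:symmetry}
If a Gibbs measure $\nu$ is invariant under a lattice $\Gamma$ and its intensity is not constant, then $\nu$ is crystalline.
\end{lemma}

\begin{proof}
The stabiliser $\Sigma$ of $\nu$ in $\CG$ is a closed subgroup containing $\Gamma$, so its Lie algebra is invariant under $\mathrm{Ad}(\Gamma)$. By Borel's density theorem~\cite{Borel}, every $\mathrm{Ad}(\Gamma)$-invariant subspace of $\mathfrak{so}(m,1)$ is $\mathrm{Ad}(\CG)$-invariant, and is therefore an ideal. Thus either $\Sigma=\CG$ or $\Sigma$ is discrete. In the first case the intensity would be constant. Hence $\Sigma$ is discrete, and it is cocompact because it contains $\Gamma$.
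\end{proof}

\section{Gibbs measures via a finite-volume space}\label{se:M}

In this section we fix $R\ge2$, $\lambda\ge1$, a lattice $\Gamma$ of girth at least $4R$, and a $\Gamma$-invariant $(R+w)$-packing $X_*\subseteq\Hm$ of point density $\rho_*>0$. The $w$-balls around the points of $X_*$ are disjoint, so $\rho_*\le1/V(w)=\me^{-2}$.

First, we discretise $M:=\Gamma\backslash\Hm$. Take a maximal set $\{z_1,\dots,z_k\}\subseteq M$ with pairwise distances at least $1$, and partition $M$ into Borel sets $C_1,\dots,C_k$ with $z_i\in C_i\subseteq B_1(z_i)$. The lifts of $C_i$ to $\Hm$, or to a finite cover of $M$, are called the \emph{cells of type $i$}. Every cell has diameter at most $2<2R$, so it contains at most one point of any $R$-packing. Distinct cells of the same type are at distance at least $4R-2>2R$.

Let $\Gamma'$ be a normal subgroup of $\Gamma$ of finite index $n$, and let $M':=\Gamma'\backslash\Hm$. The \emph{deck group} $\Gamma/\Gamma'$ acts freely and transitively on the cells of $M'$ of each type. Let $\CZ\subseteq M'$ be the preimage of $\{z_1,\dots,z_k\}$, and let $C_z$ be the cell containing $z\in\CZ$. The balls of radius $1/2$ around the points of $\CZ$ have disjoint interiors, so
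\begin{equation}\label{eq:net}
 |\CZ|\le\mu(M')/V(1/2).
\end{equation}
If $X$ is an $R$-packing in $M'$, then its preimage $\widetilde X\subseteq\Hm$ is an $R$-packing too.

Let $\ell$ be the measure on finite subsets of $M'$ given by $\int F\dd\ell=\sum_{j\ge0}\frac1{j!}\int F(\{x_1,\dots,x_j\})\dd\mu^{j}$. The hard-sphere distribution on $M'$ is
\[
 \dd\pi(X):=\Xi^{-1}\lambda^{|X|}\,\one_{X\text{ is an $R$-packing}}\dd\ell(X),
\]
where the normalising constant satisfies $\Xi\le\me^{\lambda\mu(M')}$. To \emph{update} a cell $C$ in a packing $X$, we delete $X\cap C$, set
\[
 F:=\{x\in C: d(x,X\setminus C)\ge2R\},
\]
and add a uniform point of $F$ with probability $\lambda\mu(F)/(1+\lambda\mu(F))$. Cells of the same type do not interact. So updating all cells of type $i$ independently is the same as resampling their content from $\pi$, conditionally on the content of all other cells.

Define random $R$-packings $X^0,X^1,\dots$ in $M'$ as follows. The image of $X_*$ in $M'$ has $N:=\rho_*\mu(M')$ points. Let $X^0$ consist of one uniform point from the $w$-ball around each of them, chosen independently. For $t\ge1$, obtain $X^t$ from $X^{t-1}$ by updating all cells whose type is congruent to $t$ modulo $k$. The law $\nu_t$ of $X^t$ is invariant under the deck group, so the law of $\widetilde X^t$ is $\Gamma$-invariant.

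Call a random packing $X$ in $M'$ \emph{$L$-local} if there are independent random variables $(\xi_z)_{z\in\CZ}$ such that each $X\cap C_z$ is a function of those $\xi_{z'}$ with $d(z,z')\le L$. Then
\begin{equation}\label{eq:local}
 X^t\text{ is $L$-local for }L=w+2+t(2R+2).
\end{equation}
Indeed, let $\xi_z$ contain the randomness for all updates of $C_z$ and for the initial displacement of the point of $X_*$ in $C_z$, if there is one. The set $X^0\cap C_z$ is determined by the variables within distance $w+2$ of $z$, and an update of $C_z$ inspects only the cells $C_{z'}$ with $d(z,z')\le2R+2$.

We write $\KL{\cdot}{\cdot}$ for relative entropy; see~\cite{PW} for the basic facts from information theory used below. For $t\ge1$, let $\omega_t$ be the part of $X^{t-1}$ outside the cells updated at step $t$. This part is the same in $X^t$, and the conditional law of $X^t$ given $\omega_t$ is $\pi(\,\cdot\mid\omega_t)$. So the chain rule gives
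\begin{equation}\label{eq:delta}
 \delta_t:=\KL{\nu_{t-1}}{\pi}-\KL{\nu_t}{\pi}=\E\,\KL{\nu_{t-1}(\,\cdot\mid\omega_t)}{\pi(\,\cdot\mid\omega_t)}\ge0.
\end{equation}

\begin{lemma}\label{lm:density}
We have $\sum_{t\ge1}\delta_t\le\lambda n\mu(M)$. Also, for every $t\ge0$,
\[
 \frac{\E|X^t|}{\mu(M')}\ge\frac{\rho_*}{\ln(1/\rho_*)}.
\]
\end{lemma}

\begin{proof}
On its support, $\nu_0$ has density $V(w)^{-N}=\me^{-2N}$ with respect to $\ell$. Hence
\[
 \KL{\nu_0}{\pi}=\ln\Xi-N(\ln\lambda+2)\le\lambda\mu(M')=\lambda n\mu(M),
\]
and the first statement follows by telescoping.

Let $P$ be the law of the Poisson process of intensity $\rho_*\mu$ on $M'$, so that $\dd P(X)=\me^{-N}\rho_*^{|X|}\dd\ell(X)$. Using $\KL{\nu_t}{\pi}\le\KL{\nu_0}{\pi}$, we get
\begin{align*}
 0\le\KL{\nu_t}{P}&=\KL{\nu_t}{\pi}-\ln\Xi+N+\ln(\lambda/\rho_*)\,\E|X^t|\\
 &\le-N(\ln\lambda+1)+\ln(\lambda/\rho_*)\,\E|X^t|.
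\end{align*}
Since $\ln\lambda\ge0$ and $\ln(1/\rho_*)\ge1$, it follows that
\[
 \frac{\E|X^t|}{N}\ge\frac{\ln\lambda+1}{\ln\lambda+\ln(1/\rho_*)}\ge\frac1{\ln(1/\rho_*)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:limit}
Let $\Gamma_1,\Gamma_2,\dots$ be normal subgroups of $\Gamma$ of finite index whose girths tend to infinity. Then there are times $\tau_T\le kT$ with the following property. Let $X_T$ be the packing $X^{\tau_T}$ in $\Gamma_T\backslash\Hm$. Then every subsequential weak limit of the laws of $\widetilde X_T$, as $T\to\infty$, is a $\Gamma$-invariant Gibbs measure.
\end{lemma}

\begin{proof}
Fix $T$ and use the above notation with $\Gamma'=\Gamma_T$. We first show that a step with small $\delta_t/n$ barely changes the local statistics.

\begin{claim}\label{cl:TV}
If $W$ is a union of $j$ cells of $M'$, then the total variation distance between the laws of $X^{t-1}\cap W$ and $X^t\cap W$ is at most $j\sqrt{\delta_t/n}$.
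\end{claim}

\begin{proof}
Let $S$ be the set of cells in $W$ that are updated at step $t$. We may assume that $S\ne\emptyset$. The deck group acts freely on cells, so at most $j^2$ of its elements $\gamma$ satisfy $\gamma S\cap S\ne\emptyset$. Hence we can greedily choose at least $n/j^2$ pairwise disjoint translates of $S$.

The measure $\pi(\,\cdot\mid\omega_t)$ is a product over the updated cells. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals on disjoint sets of coordinates. By invariance under the deck group, the expected relative entropy of the marginal on a translate of $S$ has the same value $\delta'$ for all translates. Thus~\eqref{eq:delta} gives $\delta'\le j^2\delta_t/n$.

By the chain rule, $\delta'$ is the relative entropy between the joint laws of $\omega_t$ and the content of $S$ at times $t-1$ and $t$. These data determine the packing inside $W$, so the claim follows from Pinsker's inequality.
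\end{proof}

Split the steps $1,\dots,kT$ into $T$ blocks of $k$ consecutive steps. By Lemma~\ref{lm:density}, in some block every step satisfies $\delta_t/n\le\lambda\mu(M)/T$. Let $\tau_T$ be the last step of such a block.

Take a test function $f$. Then $\Phi_f=\sum_C\Phi_{f,C}$, where the sum is over a finite set of cells $C$ of $\Hm$. There is a finite union of cells $W\subseteq\Hm$, independent of $T$, which contains the $2R$-neighbourhoods of these cells and is such that each $\Phi_{f,C}(X)$ depends only on $X\cap W$. Say that $W$ consists of $j$ cells. Let $T$ be so large that $W$ projects injectively to $M'$.

Fix one of the cells $C$, and let $t$ be the step of the chosen block at which its type is updated. Condition on $\eta:=\widetilde X^t\cap(W\setminus C)$, and let $F:=\{x\in C:d(x,\eta)\ge2R\}$. The cell $C$ is empty with conditional probability $1/(1+\lambda\mu(F))$, and otherwise it contains a uniform point of $F$. In the latter case every $x\in C$ has $d(x,\widetilde X^t)<2R$. Therefore both terms in the definition of $\Phi_{f,C}(\widetilde X^t)$ have conditional expectation
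\[
 \frac{\lambda}{1+\lambda\mu(F)}\int_Ff(x,\eta)\dd\mu(x).
\]
So $\E\,\Phi_{f,C}(\widetilde X^t)=0$. Applying Claim~\ref{cl:TV} to the steps $t+1,\dots,\tau_T$, we obtain
\[
 \big|\E\,\Phi_{f,C}(\widetilde X_T)\big|\le2kj\sqrt{\lambda\mu(M)/T}\;\sup|\Phi_{f,C}|.
\]
The function $\Phi_{f,C}$ is bounded, so summing over $C$ shows that $\E\,\Phi_f(\widetilde X_T)\to0$. By Lemma~\ref{lm:test}, every subsequential limit is a Gibbs measure. It is $\Gamma$-invariant because each of the approximating laws is.
\end{proof}

\section{Various estimates}\label{se:Estimates}

Let $\sigma$ be the area of the unit sphere in $\mathbb R^m$, so that $V(r)=\sigma\int_0^r\sinh^{m-1}t\dd t$. Put
\[
 v(r):=\me^{-(m-1)r}\,V(r)\quad\text{and}\quad\kappa:=\frac{\sigma}{(m-1)2^{m-1}}.
\]

\begin{lemma}\label{lm:volume}
For $r\ge0$, we have $0\le\kappa-v(r)=O\big((1+r)\me^{-\beta r}\big)$.
\end{lemma}

\begin{proof}
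We have
\[
 v(r)=(m-1)\kappa\int_0^r\me^{-(m-1)(r-t)}(1-\me^{-2t})^{m-1}\dd t.
\]
As $1-(m-1)\me^{-2t}\le(1-\me^{-2t})^{m-1}\le1$, this gives
\[
 0\le\kappa-v(r)\le\kappa\,\me^{-(m-1)r}+(m-1)^2\kappa\int_0^r\me^{-(m-1)(r-t)-2t}\dd t.
\]
Both $m-1$ and $2$ are at least $\beta$, so the right-hand side is at most $\kappa\me^{-\beta r}+(m-1)^2\kappa\,r\me^{-\beta r}$.
\end{proof}

For the rest of this section, let $M'$, $\CZ$ and the cells $C_z$ be as in Section~\ref{se:M}. Let $X$ be an $L$-local random $R$-packing in $M'$, and assume that the girth of $\Gamma'$ is larger than $2(L+R)$. We discretise $X$ by setting
\[
 Y:=\{z\in\CZ:X\cap C_z\ne\emptyset\}.
\]
Then $|Y|=|X|$, and distinct points of $Y$ are at distance at least $2R-2$. With $H$ denoting the Shannon entropy (to base $\me$), define
\[
 h(r):=\frac1{\mu(M')}\int_{M'}H\big(Y\cap B_r(x)\big)\dd\mu(x).
\]
The next lemma says that this entropy grows at least at the rate $\me^{(m-1)r}$.

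\begin{lemma}\label{lm:growth}
If $0\le r\le r'\le R$, then $\me^{-(m-1)r'}h(r')\ge\me^{-(m-1)r}h(r)$.
\end{lemma}

\begin{proof}
Let $(\xi_z)_{z\in\CZ}$ be the variables from the definition of locality, and fix any linear order on $\CZ$. For $z\in\CZ$ and $x\in M'$, consider the conditional mutual information
\[
 I_z(x,r):=I\big(Y\cap B_r(x)\,;\,\xi_z\ \big|\ (\xi_{z'})_{z'<z}\big)\ge0.
\]
It has the following three properties.
\begin{enumerate}
\item[(a)] $\sum_{z\in\CZ}I_z(x,r)=H(Y\cap B_r(x))$. This is the chain rule, as $Y$ is a function of all the $\xi_z$.
\item[(b)] $I_z(x,r)=0$ if $d(x,z)>L+r$. In this case $Y\cap B_r(x)$ is a function of the variables other than $\xi_z$, which are jointly independent of $\xi_z$.
\item[(c)] $I_z(x,r)\le I_z(x',r')$ if $d(x,x')\le r'-r$. In this case $Y\cap B_r(x)$ is a function of $Y\cap B_{r'}(x')$.
\end{enumerate}
Let $s:=r'-r$, and let $p:\Hm\to M'$ be the projection. Fix $z\in\CZ$, choose a lift $\tilde z$ of it, and let $A:=B_{L+r}(\tilde z)\subseteq\Hm$. By~\eqref{eq:flow}, both $A$ and $\phi_s(A)$ lie in $B_{L+R}(\tilde z)$, where $p$ is injective and preserves volume. Using~\eqref{eq:flow} again, then (c), and then (b), we get
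\begin{align*}
 \int_{M'}I_z(x,r')\dd\mu(x)&\ge\int_{\phi_s(A)}I_z(p(x),r')\dd\mu(x)
 =\me^{(m-1)s}\int_AI_z\big(p(\phi_s(x)),r'\big)\dd\mu(x)\\
 &\ge\me^{(m-1)s}\int_AI_z(p(x),r)\dd\mu(x)=\me^{(m-1)s}\int_{M'}I_z(x,r)\dd\mu(x).
\end{align*}
Now sum over $z$ and apply (a).
\end{proof}

By Lemma~\ref{lm:volume}, the volume of a ball grows only slightly faster than $\me^{(m-1)r}$. So Lemma~\ref{lm:growth} leaves little room for the loss of entropy that the hard-core constraint causes. We now make this precise.

\begin{lemma}\label{lm:peak}
There are constants $c_1,c_2>0$, depending only on $m$, with the following property. If $\rho:=\E|X|/\mu(M')$ is positive and $1\le r\le R-2$, then some $x\in M'$ satisfies
\[
 \E|X\cap B_{r+1}(x)|\ \ge\ c_1\,\rho\,\me^{(m-1)R}-c_2\,r\,\me^{-\beta r}\ln(2+1/\rho).
\]
\end{lemma}

\begin{proof}
Let $r':=R-2$ and $p_z:=\Prob[z\in Y]$. For $s\le r'$, a ball $B_s(x)$ contains at most one point of $Y$. The probability that it contains one is
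\[
 P_s(x):=\sum_{z\in\CZ\cap B_s(x)}p_z,
\]
and the average of $P_s$ over $M'$ is $\rho V(s)$. The random set $Y\cap B_s(x)$ is empty or a singleton, so
\begin{equation}\label{eq:H}
 H\big(Y\cap B_s(x)\big)=\sum_{z\in\CZ\cap B_s(x)}p_z\ln(\me/p_z)-\psi(P_s(x)),
\end{equation}
where
\[
 \psi(P):=P+(1-P)\ln(1-P)=\sum_{i\ge2}\frac{P^i}{i(i-1)}.
\]
Note that $P^2/2\le\psi(P)\le P^2$ for $P\in[0,1]$.

Let $\Psi(s)$ be the average of $\psi(P_s(x))$ over $x\in M'$, and let $a:=\mu(M')^{-1}\sum_{z\in\CZ}p_z\ln(\me/p_z)$. Averaging~\eqref{eq:H} gives $h(s)=aV(s)-\Psi(s)$. Thus Lemma~\ref{lm:growth} reads
\begin{equation}\label{eq:key}
 \me^{-(m-1)r}\,\Psi(r)\ \ge\ \me^{-(m-1)r'}\,\Psi(r')-a\big(v(r')-v(r)\big).
\end{equation}
Let us estimate the three terms. The function $P_r$ takes finitely many values, and
\[
 \me^{-(m-1)r}\,\Psi(r)\le v(r)\,\rho\,\max P_r\le\kappa\rho\,\max P_r.
\]
Next, by Jensen's inequality and because $\inf_{s\ge1}v(s)>0$,
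\[
 \me^{-(m-1)r'}\,\Psi(r')\ge\tfrac12\,\rho^2\,v(r')^2\,\me^{(m-1)r'}\ge c\,\rho^2\me^{(m-1)R}
\]
for some $c=c(m)>0$. Finally, the concavity of $p\ln(\me/p)$ and~\eqref{eq:net} give
\[
 a\le\rho\ln\frac{\me}{\rho V(1/2)}=O\big(\rho\ln(2+1/\rho)\big),
\]
while $v(r')-v(r)\le\kappa-v(r)=O(r\me^{-\beta r})$ by Lemma~\ref{lm:volume}.

Substitute these bounds into~\eqref{eq:key} and divide by $\kappa\rho$. This proves the stated lower bound for $\max P_r$. It remains to observe that $P_r(x)\le\E|X\cap B_{r+1}(x)|$, because $C_z\subseteq B_1(z)$ for every $z$.
\end{proof}

\section{Dense periodic packings}\label{se:Dense}

For a discrete set that is invariant under a lattice, the point density can be computed in the quotient by any finite-index subgroup of positive girth. It does not depend on the choice of this subgroup, and it is preserved by isometries.

\begin{lemma}\label{lm:dense}
For every $J\ge1$ there is $c=c(m,J)>0$ such that, for every $R\ge1$, there are $J$ pairwise incommensurable lattices in $\CG$, each of which preserves an $R$-packing of point density at least $c\,\me^{-(m+\beta-2)R}$.
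\end{lemma}

\begin{proof}
First, let $m=2$, so that we need point density at least $c\,\me^{-R}$. For $n\ge7$, consider the tiling of $\mathbb H^2$ by equilateral triangles with all angles equal to $2\pi/n$. Its vertex set is invariant under the $(2,3,n)$ triangle group, which is a lattice. The Voronoi cells of the vertices are regular $n$-gons of area $\pi(n-6)/3$, whose inradius $R_n$ satisfies
\[
 \me^{R_n}\ge\cosh R_n=\frac1{2\sin(\pi/n)}\ge\frac n{2\pi}.
\]
So, for $n\ge n_0:=\lceil2\pi\me^R\rceil$, the vertices form an $R$-packing of point density $3/(\pi(n-6))$. By Bertrand's postulate, there are $J$ primes $n$ between $n_0$ and $2^Jn_0$. The invariant trace field of the $(2,3,n)$ triangle group is $\mathbb Q(\cos(2\pi/n))$, and this field is a commensurability invariant (see~\cite{MR}). For a prime $n$ it has degree $(n-1)/2$, so our $J$ lattices are pairwise incommensurable.

Now let $m\ge3$, so that we need point density at least $c\,\me^{-mR}$. Let $p$ be one of the first $J$ primes different from $3$, and let $\mathcal O:=\mathbb Z[\sqrt p]$. On $\mathbb R^{m+1}$, consider the forms
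\[
 \langle x,y\rangle:=\sum_{i=1}^mx_iy_i-\sqrt p\,x_{m+1}y_{m+1},\qquad Q(x):=\langle x,x\rangle.
\]
Identify $\Hm$ with the sheet $\{x:Q(x)=-\sqrt p,\ x_{m+1}>0\}$, on which
\begin{equation}\label{eq:cosh}
 Q(x-y)=2\sqrt p\,\big(\cosh d(x,y)-1\big).
\end{equation}
Let a bar denote the Galois conjugation $\sqrt p\mapsto-\sqrt p$, and note that the conjugate form $\overline Q$ is positive definite. Let $\Lambda_p$ be the group of matrices in $\mathrm{SL}_{m+1}(\mathcal O)$ that preserve $Q$ and the sheet. By the theorems of Borel and Harish-Chandra~\cite{BHC} and Mostow and Tamagawa~\cite{MT}, $\Lambda_p$ is discrete and cocompact in $\CG$. Let $S\subseteq\mathcal O^{m+1}$ be the $\Lambda_p$-orbit of $(0,\dots,0,1)$. Its point density is a positive number that depends only on $m$ and $p$.

Let $q=3^j$ be the least power of $3$ with $q^4\ge8p\,\me^{2R}$. Split $S$ into residue classes modulo $q\mathcal O^{m+1}$. The group $\Lambda_p$ permutes the non-empty classes transitively, and each of them is invariant under the finite-index subgroup $\Gamma_p$ of matrices congruent to the identity modulo $q$. Thus all non-empty classes have the same point density.

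\begin{claim}\label{cl:classes}
There are at most $9q^{2m}$ non-empty classes.
\end{claim}

\begin{proof}
We count the solutions of $Q(x)\equiv-\sqrt p$ modulo powers of $3$. Modulo $3$, there are at most $9^{m+1}$ of them. Let $x$ be a solution modulo $3^i$, where $i\ge1$. Then $x+3^iy$ is a solution modulo $3^{i+1}$ exactly when $2\langle x,y\rangle$ takes one prescribed value in $\mathcal O/3\mathcal O$. Since $2\langle x,x\rangle\equiv-2\sqrt p$ is a unit modulo $3$, the linear map $y\mapsto2\langle x,y\rangle$ is onto $\mathcal O/3\mathcal O$. So $x$ has $9^m$ lifts. Altogether, there are at most $9^{m+1}\cdot9^{m(j-1)}=9q^{2m}$ solutions modulo $q$.
\end{proof}

\begin{claim}\label{cl:separated}
Every class is an $R$-packing.
\end{claim}

\begin{proof}
Let $x\ne y$ lie in the same class, and write $x-y=qz$ with $z\in\mathcal O^{m+1}$. By~\eqref{eq:cosh}, we have $Q(z)>0$. The form $\overline Q$ is positive definite and takes the value $\sqrt p$ at both $\bar x$ and $\bar y$. So the triangle inequality gives
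\[
 0<\overline{Q(z)}=q^{-2}\,\overline Q(\bar x-\bar y)\le4\sqrt p/q^2.
\]
The product $Q(z)\,\overline{Q(z)}$ is a positive integer, and hence $Q(x-y)=q^2Q(z)\ge q^4/(4\sqrt p)$. By~\eqref{eq:cosh},
\[
 \me^{d(x,y)}\ge\cosh d(x,y)\ge\frac{q^4}{8p}\ge\me^{2R}.\qedhere
\]
\end{proof}

By the minimality of $q$, we have $q^2\le9\sqrt{8p}\,\me^R$. So the two claims show that $\Gamma_p$ preserves an $R$-packing of point density at least $c\,\me^{-mR}$.

Finally, suppose that $\Gamma_p$ and $\Gamma_{p'}$ are commensurable for some $p\ne p'$. The trace of an isometry, acting on $\mathbb R^{m+1}$, is invariant under conjugation and under linear changes of coordinates. Thus all elements of some finite-index subgroup of $\Gamma_p$ have their traces in $\mathbb Q(\sqrt p)\cap\mathbb Q(\sqrt{p'})=\mathbb Q$. For such an element $\gamma$ we have $|\mathrm{tr}\,\gamma|=|\mathrm{tr}\,\bar\gamma|\le m+1$, because $\bar\gamma$ preserves a positive definite form. This is impossible: every lattice contains a loxodromic element, and the traces of its powers are unbounded.
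\end{proof}

\section{Proofs of Theorems~\ref{th:main}--\ref{th:criterion}}\label{se:Proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
Let $R$ be sufficiently large in terms of $m$. None of the lower bounds on $R$ below depends on $\lambda$ or on the lattice. Let $X_*$ be the given packing and let $\rho_*$ be its point density. By Lemma~\ref{lm:girth}, we may replace $\Gamma$ by a finite-index subgroup and assume that its girth is at least $4R$. So we are in the setting of Section~\ref{se:M}.

For $T\ge1$, let $L_T:=w+2+kT(2R+2)$. Use Lemma~\ref{lm:girth} to choose a normal finite-index subgroup $\Gamma_T\subseteq\Gamma$ of girth larger than $2(L_T+R)$, and let $M_T:=\Gamma_T\backslash\Hm$. Let $X_T$ be the random packing in $M_T$ given by Lemma~\ref{lm:limit}. It is $L_T$-local by~\eqref{eq:local}. As $\Omega$ is compact, we may pass to a subsequence along which the laws of $\widetilde X_T$ converge weakly. By Lemma~\ref{lm:limit}, the limit $\nu$ is a $\Gamma$-invariant Gibbs measure. Let $u$ be its intensity. For every compactly supported continuous function $g$, we have
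\begin{equation}\label{eq:conv}
 \E\sum_{x\in\widetilde X_T}g(x)\ \longrightarrow\ \int_{\Hm}g\,u\dd\mu.
\end{equation}
Put $\rho_T:=\E|X_T|/\mu(M_T)$. Taking $g$ with $\sum_{\gamma\in\Gamma}g(\gamma x)=1$ for all $x$, we see from~\eqref{eq:conv} and the $\Gamma$-invariance that $\rho_T\to\bar u$.

The function $x/\ln(1/x)$ is increasing on $(0,1)$. Hence Lemma~\ref{lm:density} and the assumption on $\rho_*$ give
\begin{equation}\label{eq:rhoT}
 \rho_T\,\me^{(m-1)R}\ \ge\ \frac{\me^{-3\beta R/5}}{(m+1)R}.
\end{equation}
In particular, $\ln(2+1/\rho_T)=O(R)$. Apply Lemma~\ref{lm:peak} to $X_T$ with $r:=2R/3$. The subtracted term there is $O(R^2\me^{-2\beta R/3})$. Since $2/3>3/5$ and $R$ is large, \eqref{eq:rhoT} shows that this is at most half of the main term. So there is $x_T\in\Hm$ with
\[
 \E|\widetilde X_T\cap B_{r+1}(x_T)|\ \ge\ \tfrac12\,c_1\,\rho_T\,\me^{(m-1)R}.
\]

By the $\Gamma$-invariance, we can choose all $x_T$ in one compact set and, passing to a further subsequence, assume that $x_T\to x$. Apply~\eqref{eq:conv} to a function $g$ with values in $[0,1]$ that equals $1$ on $B_{r+3/2}(x)$ and vanishes outside $B_{r+2}(x)$. We obtain
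\[
 V(r+2)\,\max u\ \ge\ \int_{\Hm}g\,u\dd\mu\ \ge\ \tfrac12\,c_1\,\bar u\,\me^{(m-1)R}.
\]
Since $V(r+2)\le\kappa\,\me^{(m-1)(2R/3+2)}$ by Lemma~\ref{lm:volume}, it follows for large $R$ that
\[
 \frac{\max u}{\bar u}\ \ge\ \frac{c_1}{2\kappa}\,\me^{(m-1)(R/3-2)}\ \ge\ \me^{(m-1)R/4}.
\]
This is~\eqref{eq:peak}. In particular, $u$ is not constant, so $\nu$ is crystalline by Lemma~\ref{lm:symmetry}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:many}]
Apply Lemma~\ref{lm:dense} with $R+w$ in place of $R$. We obtain $J$ pairwise incommensurable lattices, each preserving an $(R+w)$-packing of point density at least $c'\me^{-(m+\beta-2)R}$, where $c'=c'(m,J)>0$. For $\beta\in\{1,2\}$ we have $\beta-1<3\beta/5$. So this density exceeds $\me^{-(m-1+3\beta/5)R}$ once $R$ is large in terms of $m$ and $J$.

For each of these lattices and each $\lambda\ge1$, Theorem~\ref{th:criterion} provides a crystalline Gibbs measure that satisfies~\eqref{eq:peak}. The case $J=1$ is Theorem~\ref{th:main}. The symmetry group of each measure is a lattice containing a finite-index subgroup of the lattice that we started with, so these two lattices are commensurable. Therefore the $J$ symmetry groups are pairwise incommensurable, which proves Theorem~\ref{th:many}.
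\end{proof}

\end{document}
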